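\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\OPT}{\operatorname{OPT}}
\newcommand{\hit}{\operatorname{hit}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\eps}{\varepsilon}

\title{Approximability of Precedence Scheduling for Unit-Length Jobs:\\
Beating List Scheduling by an Inverse Polylogarithm}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scheduling $n$ unit-length jobs with precedence constraints on $m$ identical machines is one of the oldest problems in approximation algorithms. List scheduling (Graham, 1966) has ratio $2-1/m$, and later algorithms with running time polynomial in $n$ and $m$ have changed only the constant in front of $1/m$. Every constant ratio below $2$ is now known to be NP-hard (Jansen and Ohnesorge, 2026). What remains is the rate at which the best ratio tends to $2$.

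\smallskip
We show that this rate is inverse polylogarithmic. We give a deterministic polynomial-time $(2-\Omega(1/\log^2 n))$-approximation, which extends to preemptive scheduling of jobs with arbitrary lengths. Conversely, unless SAT has randomized subexponential-time algorithms, the ratio $2-(\log n)^{-1/4+\eps}$ cannot be achieved. The same reduction rules out a $(\log m)^{1/4-\eps}$-approximation for unit-length jobs on related machines.

\smallskip
The algorithm maintains lower bounds on the time between pairs of jobs. A ball-growing argument either raises one of these bounds or finds a place where idle slots can be filled. For the hardness results, we amplify the quasi-random PCP of (Khot, 2006) to a nearly optimal gap for hitting small sets, and turn this gap into a layered graph that can be pipelined only in the yes case.
\end{abstract}

\tableofcontents

\section{Introduction}

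In precedence scheduling, the jobs are partially ordered, and we want to finish all of them as early as possible on $m$ machines. On identical machines there are two obvious lower bounds on the makespan: the average load and the length of the longest chain. Graham~\cite{Gra66} observed that a greedy schedule is no longer than their sum, and obtained the ratio $2-1/m$. Improving on this is the first of the ten open problems of Schuurman and Woeginger~\cite{SW99}.

For unit-length jobs, the algorithm of Coffman and Graham has ratio $2-2/m$~\cite{CG72,LS77}, and that of Gangal and Ranade has ratio $2-7/(3m+1)$ for $m\ge4$~\cite{GR08}. With preemption and arbitrary lengths, the algorithm of Muntz and Coffman has ratio $2-2/m$~\cite{MC70,LS77}. A fixed number of machines is much easier. There the approximation scheme of Levey and Rothvoss~\cite{LR16} was recently superseded by exact polynomial-time algorithms for unit-length jobs~\cite{OAI26a,Jan26}. When $m$ is part of the input, we know of no published guarantee better than $2-O(1/m)$.

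On the hardness side, the bound $4/3$ of Lenstra and Rinnooy Kan~\cite{LRK78} was raised to $2-\eps$ by Svensson~\cite{Sve11} under a variant of the Unique Games Conjecture, and by Bazzi and Norouzi-Fard~\cite{BN15} under a hypothesis on layered graphs. Jansen and Ohnesorge~\cite{JO26}, building on the hardness of uniform sparsest cut~\cite{OAI26b,Bon26}, proved that $2-\eps$ is NP-hard for every constant $\eps>0$. The situation thus resembles that of vertex cover, where the interest lies in the lower-order term. For scheduling, it was open whether one can gain more than $O(1/m)$ over the ratio $2$.

In this work, we show that one can gain an inverse polylogarithm for every number of machines, and that one cannot gain more. Throughout, $n\ge2$ is the number of jobs.

\begin{theorem}\label{thm:alg}
For some absolute constant $c>0$, there is a deterministic polynomial-time $(2-c/\log^2n)$-approximation for scheduling unit-length jobs with precedence constraints on identical machines. The same holds for preemptive scheduling of jobs with arbitrary lengths.
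\end{theorem}

Our lower bounds use the following standard assumption.
\begin{equation}\label{eq:ass}
\text{For some $\eta>0$, SAT is not in $\mathsf{BPTIME}(2^{n^{\eta}})$.}\tag{$*$}
\end{equation}

\begin{theorem}\label{thm:identical}
Assume \eqref{eq:ass}. For every constant $\eps>0$, scheduling unit-length jobs with precedence constraints on identical machines has no quasi-polynomial-time $(2-(\log n)^{-1/4+\eps})$-approximation, with or without preemption.
\end{theorem}

Under \eqref{eq:ass}, the best polynomial-time ratio is therefore $2-(\log n)^{-\Theta(1)}$.

The same reduction applies to machines that are not identical. On related machines, which have different speeds, the best published ratio is $O(\log m/\log\log m)$~\cite{CS99,Li17}, and whether a constant is possible is the second problem in~\cite{SW99}. Davies, Kulkarni, Rothvoss, Sandeep, Tarnawski, and Zhang~\cite{DKRSTZ22} introduced Unique-Machine Precedence Scheduling (UMPS), in which each job has one eligible machine. They showed that sufficiently strong hardness of UMPS would answer this question. Guruswami, Ren, and Tang~\cite{GRT26} then proved that unit-length UMPS is hard within $(\log n)^\gamma$ for an unspecified $\gamma>0$, unless NP has quasi-polynomial-time algorithms. Their instances have a machine for every vertex and hyperedge of a hypergraph. The transfer to related machines needs one speed class per machine, so it calls for hard instances with very few machines. We construct such instances.

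\begin{theorem}\label{thm:related}
Assume \eqref{eq:ass}. For every constant $\eps>0$, neither of the following has a quasi-polynomial-time algorithm:
\begin{enumerate}
\item $(\log m)^{1/4-\eps}$-approximating precedence scheduling of unit-length jobs on related machines;
\item $(\log n)^{1/4-\eps}$-approximating unit-length UMPS. Here the gap is $\Omega(m)$, which is within a constant factor of the trivial ratio $m$.
\end{enumerate}
\end{theorem}

Several questions remain open here. We do not close the gap between the exponents $2$ and $1/4$, and Theorem~\ref{thm:alg} does not cover nonpreemptive jobs of arbitrary lengths. Assumption \eqref{eq:ass} is stronger than the one in~\cite{GRT26}, and we do not settle the conjecture of~\cite{DKRSTZ22} that UMPS is hard within a polynomial factor.

\subsection{Proof overview}

\paragraph{The algorithm.}
Consider first an instance in which each level of the precedence order has $1.1m$ jobs. Running the levels in turn takes two steps per level. Suppose that two consecutive levels contain sets $B$ and $A$ of $0.1m$ jobs each, with no constraint between them. Running $B$ together with $A$ finishes both levels in three steps. Finding such a \emph{split} is a balanced biclique problem, which we cannot solve directly.

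Instead we look at $O(\log n)$ consecutive levels at once. If every job of the first level has few descendants in the later ones, then ball growing, in the style of~\cite{Awe85,LR99}, assembles these small sets of descendants into a split. The same holds backwards from the last level. Otherwise we find a job $u$ in the first level with many descendants and a job $v$ in the last with many ancestors. Then either a step can be saved at the middle level, or more than $m$ of its jobs lie between $u$ and $v$. In the latter case, $u$ and $v$ are further apart in every schedule than their levels suggest. We record this and start again, much as Garey and Johnson~\cite{GJ76} tighten deadlines by counting jobs. When nothing more is recorded, we save one step for every $O(\log n)$ levels.

In general the work may be concentrated in bursts of very different sizes. We apply the same argument to intervals of $y$ levels, for $y$ decreasing through the powers of two. Now a split has to leave a margin of $\Theta(y)$ levels. These margins add up during ball growing, which costs the second logarithm.

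\paragraph{The reduction.}
We start from a set system with a very strong gap. In the yes case, some set $F$ of density $p$ meets only a $p^{1-\eps}$ fraction of the members. In the no case, every set of density $p^3$ meets nearly all of them. A vertex of our layered graph is a tuple of $p^{-2}$ elements. Its predecessors are obtained by overwriting about $p^{-1}$ coordinates with elements from prescribed members of the system.

In the yes case, order each layer by the number of coordinates in $F$. This number has standard deviation about $p^{-1/2}$ but grows by only about $p^{-\eps}$ along an arc, so about $L=p^{-1/2}$ layers can run as a pipeline. In the no case, the prescribed members are as useful as arbitrary overwrites, and concentration of measure joins any two large sets.

There is one complication. A vertex must remember the members used in earlier layers, and a scheduler could pipeline by sorting on this history. We therefore scramble the history along an expander in each layer, and show that the yes case survives. The graph has size about $\exp(p^{-2})=\exp(L^4)$.

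We fix the definitions in Section~\ref{sec:pre}, give the algorithm in Section~\ref{sec:alg} and the reduction in Section~\ref{sec:red}, and construct the set system in Section~\ref{sec:amp}.

\section{Preliminaries}\label{sec:pre}

\begin{definition}[Precedence Scheduling]
An instance has a set of jobs with a strict partial order $\prec$, and $m$ machines. A machine runs one job at a time, and if $u\prec v$, then $v$ may start only after $u$ is complete. We write $\OPT$ for the minimum makespan. A unit-length job takes time $1$ on \emph{identical} machines, and time $1/s$ on a \emph{related} machine of speed $s$. In \emph{UMPS} it takes time $1$ and has a prescribed machine. With \emph{preemption}, a job may be interrupted and later resumed on any machine.
\end{definition}

For unit-length jobs on identical machines without preemption, we may assume integral starting times. We call the time slots \emph{steps}.

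\begin{definition}[The $L$-Layer Pipelining Problem]
The input consists of disjoint layers $V_1,\dots,V_L$ of a common size $M$ divisible by $L$, with arcs from each layer to the next. The task is to distinguish two cases:
\begin{itemize}
\item (Yes) There is a coloring $\chi$ with colors in $[L]$, using each color $M/L$ times in each layer, such that $\chi(u)\le\chi(v)+1$ for every arc $(u,v)$.
\item (No) For each $\ell\ge 2$, any two subsets of $V_{\ell-1}$ and $V_\ell$ of size at least $M/L$ are joined by an arc.
\end{itemize}
\end{definition}

This is a version of the problem in the hypothesis of~\cite{BN15}, in which we let $L$ grow.

\begin{definition}[Set Systems]
A \emph{system} $(U,\G)$ is a finite set $U$ with a nonempty multiset $\G$ of subsets of $U$, called \emph{members}. For $S\subseteq U$, let $\mu(S)=|S|/|U|$ be its density, and let $\hit(S)$ be the fraction of members that intersect $S$.
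\end{definition}

We describe $\G$ by saying how to sample a member. Our source of hardness is the following consequence of Khot's quasi-random PCP; see also~\cite{AMS11}.

\begin{theorem}[\cite{Kho06}]\label{thm:khot}
For every sufficiently small $\eta>0$, there are an integer $d_0$, constants $0<\beta<\alpha<1$, and a bounded-error randomized reduction with the following properties. Given a SAT instance of size $n$, it runs in time $2^{O(n^\eta)}$ and outputs a set $X$ and a multiset $\Q$ of $d_0$-tuples from $X$, called hyperedges. Each entry of a random hyperedge is uniform on $X$, and:
\begin{itemize}
\item (Yes) If the instance is satisfiable, some half of $X$ contains at least an $\alpha$ fraction of the hyperedges.
\item (No) Otherwise, every half of $X$ contains at most a $\beta$ fraction of the hyperedges.
\end{itemize}
\end{theorem}

Khot's values are $\alpha=(1-O(1/d_0))2^{-(d_0-1)}$ and $\beta=2^{-d_0}+2^{-20d_0}$, with $d_0$ large. We use only that $\alpha>\beta$.

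\section{An Algorithm for Identical Machines}\label{sec:alg}

Throughout this section, we work with an instance of $N$ unit-length jobs, and put
\[
K=\lceil\log_2N\rceil,\qquad D=20K+41.
\]

\subsection{Distance Tables and Labelings}

A \emph{distance table} gives an integer $d(u,v)\ge1$ for each pair $u\prec v$, subject to two conditions. First, in every feasible schedule, $v$ runs at least $d(u,v)$ steps after $u$. Second, $d(u,w)\ge d(u,v)+d(v,w)$ whenever $u\prec v\prec w$. We begin with the table of longest path lengths.

A \emph{violation} is a pair for which we have proved that the first condition also holds with $d(u,v)+1$. On finding one, we raise that entry, restore the second condition by a longest path computation, and restart the algorithm. All entries stay below $N$, so there are at most $N^3$ restarts.

A \emph{labeling} is a map $\lambda$ from the jobs to $[\Lambda]$ with $\lambda(v)-\lambda(u)\ge d(u,v)$ for all $u\prec v$. \emph{Level} $\ell$ consists of the $n_\ell\ge0$ jobs with label $\ell$. The \emph{earliest labeling} sets $\lambda(v)=1+\max_{u\prec v}d(u,v)$, and $\lambda(v)=1$ for minimal jobs. Let $H$ be its number of levels. Then $H\le\OPT$.

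Define the \emph{credit} of level $\ell$ to be $1+n_\ell/m-\lceil n_\ell/m\rceil\in(0,1]$. A level is \emph{perfect} if $m$ divides $n_\ell$, in which case its credit is $1$. A level is \emph{small} if $n_\ell\le m$, in which case its credit is at least $n_\ell/m$. Other levels than the small ones are \emph{big}. Running the levels in order gives makespan
\begin{equation}\label{eq:saving}
\sum_\ell\lceil n_\ell/m\rceil=\frac Nm+H-\text{saving},
\qquad\text{where}\quad
\text{saving}=(\text{total credit})-(\Lambda-H).
\end{equation}
Both $N/m$ and $H$ are at most $\OPT$. Our goal is a saving of $\Omega(N/(mK^2))$.

Given a labeling, the \emph{slack} of a pair $u\prec v$ is
\[
s(u,v)=\lambda(v)-\lambda(u)-d(u,v)\ge0.
\]
We put $s(u,u)=0$, and $s(u,v)=\infty$ for all other pairs. Slack satisfies the triangle inequality. For a nonnegative integer function $\delta$, the map $\lambda+\delta$ is again a labeling exactly when
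\begin{equation}\label{eq:delay}
\delta(u)-\delta(v)\le s(u,v)\qquad\text{for all }u\prec v.
\end{equation}
Such a relabeling is \emph{confined} to an interval of levels with \emph{cost} $j$ if $\delta=0$ before the interval, $\delta=j$ after it, and $0\le\delta\le j$ on it. It stretches the interval by $j$ levels and keeps all other levels intact. Relabelings confined to disjoint intervals can be applied one after another, since none of them changes the slacks inside the other intervals.

\begin{lemma}\label{lem:viol}
Let $C$ be a set of jobs in $y$ consecutive levels. Suppose that $u\prec w\prec v$ and $s(u,w),s(w,v)\le\xi$ for every $w\in C$. If $|C|>m(y+2\xi)$, then $(u,v)$ is a violation.
\end{lemma}
\begin{proof}
Suppose a feasible schedule, which runs each job $w$ in step $t(w)$, has $t(v)-t(u)\le\lambda(v)-\lambda(u)$. For $w\in C$,
\[
t(u)+\lambda(w)-\lambda(u)-\xi\le t(w)\le t(v)-\lambda(v)+\lambda(w)+\xi\le t(u)+\lambda(w)-\lambda(u)+\xi.
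\]
So $C$ occupies at most $y+2\xi$ steps, which is impossible. Hence every schedule has $t(v)-t(u)>\lambda(v)-\lambda(u)\ge d(u,v)$.
\end{proof}

\subsection{Ball Growing}

Let $W_0,\dots,W_K$ be disjoint sets of jobs with arbitrary \emph{links} between consecutive sets, and let $a_0,\dots,a_K$ be positive integer \emph{targets}. For $B\subseteq W_i$, let $\mathcal N(B)$ be the set of jobs of $W_{i+1}$ linked to $B$. A \emph{split} is a pair $B\subseteq W_i$, $A\subseteq W_{i+1}$ with $|B|\ge a_i$, $|A|\ge a_{i+1}$, and no link between them. The \emph{cone} of $u\in W_0$ in $W_i$ is $\mathcal N^i(\{u\})$.

\begin{lemma}\label{lem:ball}
Suppose every $|W_i|$ is at least $6\max_ja_j$. In polynomial time, we can find either a split or a job of $W_0$ whose cone in $W_K$ has size at least $a_K$.
\end{lemma}
\begin{proof}
Suppose all cones in $W_K$ are smaller than $a_K$. If some job has a cone $C$ of size at least $a_i$ in some $W_i$, take the last such $i$ for that job. Then $|\mathcal N(C)|<a_{i+1}$, so $(C,W_{i+1}\setminus\mathcal N(C))$ is a split. We may therefore assume that every cone in every $W_i$ is smaller than $a_i$.

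We grow sets $A_i\subseteq W_i$, initially empty, keeping $A_K=\emptyset$ and
\[
|\mathcal N(A_i)\setminus A_{i+1}|\le2|A_i|\qquad(0\le i<K).
\]
As long as $|A_i|<a_i$ for all $i$, pick $u\in W_0\setminus A_0$. Put $R_0=\{u\}$ and $R_{i+1}=\mathcal N(R_i)\setminus A_{i+1}$. Since $2^K\ge N$, there is a first $i<K$ with $|R_{i+1}|\le2|R_i|$. Add $R_i$ to $A_i$. This set is nonempty and disjoint from $A_i$, so we make progress and keep the invariant.

Eventually some $|A_i|$ reaches $a_i$. The last set added lies in a cone, so $|A_i|<2a_i$. Hence $|\mathcal N(A_i)|<a_{i+1}+4a_i$, and $(A_i,W_{i+1}\setminus\mathcal N(A_i))$ is a split.
\end{proof}

We always apply this lemma to $2K+3$ sets $W_{-K-1},\dots,W_{K+1}$: once to $W_{-K-1},\dots,W_{-1}$, and once in reverse order to $W_{K+1},\dots,W_1$. Unless a split is found, we obtain
\begin{equation}\label{eq:cones}
\begin{aligned}
&u\in W_{-K-1}\text{ with cones }C_{-1}\subseteq W_{-1},\ C_0\subseteq W_0,&&|C_{-1}|\ge a_{-1},\\
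&v\in W_{K+1}\text{ with backward cones }C'_1\subseteq W_1,\ C'_0\subseteq W_0,&&|C'_1|\ge a_1.
\end{aligned}
\end{equation}
There is no link between $C_{-1}$ and $W_0\setminus C_0$, and none between $W_0\setminus C'_0$ and $C'_1$.

\subsection{Filling Idle Slots}

We first handle single levels.

\begin{lemma}\label{lem:big}
Given $2K+3$ big levels, we can find in polynomial time either a violation or a relabeling confined to the interval they span. In the latter case, if its cost is $j$, the stretched interval has total credit at least $j+1/6$.
\end{lemma}
\begin{proof}
Call the levels $W_{-K-1},\dots,W_{K+1}$. Let $a_i\in[m]$ be congruent to $|W_i|$ modulo $m$. If some $a_i>m/6$, that level has credit more than $1/6$, and we change nothing. Otherwise use the $a_i$ as targets, and link the pairs of slack $0$.

Suppose that $B$ and $A$ are subsets of levels $\ell<\ell'$, with no pair of slack $0$ between them. Let $P(B,A)$ consist of
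\begin{itemize}
\item the jobs $w$ with $\lambda(w)<\ell'$ and $s(b,w)=0$ for some $b\in B$,
\item the jobs of level $\ell'$ outside $A$, and all jobs in later levels.
\end{itemize}
The indicator of $P(B,A)$ satisfies \eqref{eq:delay}. Indeed, if $w\prec w'$ and only $w$ is in the set, then $w$ is of the first kind. If also $s(w,w')=0$, then $w'$ has slack $0$ from $B$, so it is either of the first kind or in $A$, and both are impossible.

If we find a split $(B,A)$, shrink both sets to their exact targets and relabel by this indicator. The cost is $1$. The new level $\ell$ is the old one without $B$, and the new level $\ell'+1$ is the old level $\ell'$ without $A$. Both are perfect.

Otherwise we have \eqref{eq:cones}. If $|C_0\cap C'_0|>m$, Lemma~\ref{lem:viol} with $y=1$ and $\xi=0$ gives a violation. If not, at least $|W_0|-m\ge a_0$ jobs of $W_0$ lie outside this intersection. Choose disjoint $A\subseteq W_0\setminus C_0$ and $B\subseteq W_0\setminus C'_0$ with $|A|+|B|=a_0$. Choose also $B^-\subseteq C_{-1}$ of size $a_{-1}$ and $A^+\subseteq C'_1$ of size $a_1$.

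Relabel by the sum of the indicators of $P(B^-,A)$ and $P(B,A^+)$. Every successor of a job in the second set belongs to the first. So at most one indicator drops along any pair, and \eqref{eq:delay} holds. The cost is $2$. Three new levels consist exactly of $W_{-1}\setminus B^-$, $W_0\setminus(A\cup B)$, and $W_1\setminus A^+$, and they are perfect.
\end{proof}

Next we handle bursts. A \emph{$y$-batch} is a sequence of $2K+3$ intervals of levels. Each has at most $y$ levels and at least $Dmy$ jobs, and at least $10y$ levels lie between consecutive intervals.

\begin{lemma}\label{lem:batch}
Given a $y$-batch, we can find in polynomial time either a violation or a relabeling of cost $8y$ confined to the interval it spans. In the latter case, the stretched interval contains two disjoint \emph{zones} of $7y$ consecutive levels, each with at least $5y$ perfect levels.
\end{lemma}
\begin{proof}
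Let $W_{-K-1},\dots,W_{K+1}$ be the job sets of the intervals. Use the target $10ym$ for each, and link the pairs of slack less than $10y$. Suppose we obtain \eqref{eq:cones}. If $W_0\setminus C_0$ or $W_0\setminus C'_0$ has at least $10ym$ jobs, we have a split. Otherwise
\[
|C_0\cap C'_0|>(D-20)my=m(y+2\xi),\qquad\text{where }\xi=10y(K+1).
\]
By the triangle inequality, these jobs have slack at most $\xi$ from $u$ and to $v$. Lemma~\ref{lem:viol} gives a violation.

It remains to use a split $(B,A)$ between consecutive intervals $I$ and $I'$. Add to $B$ all its descendants in $I$, and add to $A$ all its ancestors in $I'$. Comparable jobs within one interval have slack at most $y$, so now
\begin{equation}\label{eq:far}
s(w,w')\ge8y\qquad\text{for all }w\in B,\ w'\in A.
\end{equation}
Let $b$ be the last level of $I$ and $a$ the first level of $I'$. The zones are $[b+1,b+7y]$ and $[a+y,a+8y-1]$, which are disjoint as $a-b>10y$. Outside $A\cup B$, define
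\[
\delta(w)=\begin{cases}
0,&\lambda(w)\le b,\\
\max\{0,\ 8y-\min_{w'\in B}s(w',w)\},&b<\lambda(w)<a,\\
8y,&\lambda(w)\ge a.
\end{cases}
\]
Call the jobs in the second case \emph{middle} jobs. So far, only middle jobs have landed in the zones.

We place $B$ in the first zone. Keep a pointer to a level of $I$, starting at the first. For each of the first $6y$ levels of the zone, in order, add the least number of jobs of $B$ from the pointed level that makes it perfect. If too few remain, add all of them and advance the pointer by one. This uses fewer than $6ym<|B|$ jobs, so the pointer stays in $I$, and at least $5y$ levels become perfect. In each of the last $y$ levels of the zone, add all remaining jobs of $B$ from the pointed level and advance. We place $A$ in the second zone in the same way.

All jobs of $A\cup B$ get delays in $[0,8y]$. Each level of a zone receives jobs of $B$ or $A$ from just one old level, and the pointer advances at most once per level. So within $B$, and within $A$, jobs from later levels get no smaller delays.

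We check \eqref{eq:delay} for a pair $w\prec w'$. It is immediate if $\delta(w)=0$ or $\delta(w')=8y$. Since $B$ is closed upwards in $I$ and $A$ is closed downwards in $I'$, the only other pairs have both jobs in $B$, the middle, or $A$.
\begin{itemize}
\item Pairs within $B$ or within $A$ were treated above.
\item If $w\in B$ and $w'$ is a middle job, then $\delta(w')\ge8y-s(w,w')$.
\item If $w\in B$ and $w'\in A$, use \eqref{eq:far}.
\item If both are middle jobs, use the triangle inequality.
\item If $w$ is a middle job and $w'\in A$, then \eqref{eq:far} and the triangle inequality give $\delta(w)\le s(w,w')$.\qedhere
\end{itemize}
\end{proof}

\subsection{Proof of Theorem~\ref{thm:alg}}

\paragraph{Preprocessing.}
Consider an instance with $n$ unit-length jobs. If $n\le m$, or if the longest chain is shorter than $n/(2m)$, running the levels in order has ratio at most $3/2$. If $m<n$ and $n$ is bounded, Graham's bound suffices. So assume that none of these holds.

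Put $n$ copies of the instance in series, with all jobs of each copy preceding all jobs of the next. The new instance has $N=n^2$ jobs and $n$ times the optimum. In any schedule the copies occupy disjoint periods, so the best copy inherits the approximation ratio. By \eqref{eq:saving}, it suffices to obtain a saving of $\Omega(N/(mK^2))$ for the new instance.

Let $Y$ be the least power of two with $Y\ge n/m$, so that $mY\le2n$. In any labeling, each copy spans at least $n/(2m)$ levels of its own. Hence any $Y$ consecutive levels contain at most $2Ym+2n\le4Ym$ jobs.

\paragraph{The Phases.}
Start with the earliest labeling for the current table, and restart whenever a violation is found. We analyze the final run. Jobs are \emph{live} or \emph{dead}; this is only bookkeeping, and initially all are live. The \emph{regions} are the maximal intervals of levels outside the zones created so far. For $y=Y,Y/2,\dots,1$, phase $y$ does the following.
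\begin{enumerate}
\item Cut each region into \emph{cells} of $y$ levels, the last possibly shorter. A cell is \emph{heavy} if it contains at least $Dmy$ live jobs. Declare all jobs in heavy cells dead.
\item In each region, take every eleventh heavy cell, and group these consecutively into as many $y$-batches as possible. Apply Lemma~\ref{lem:batch} to each batch.
\item Declare all jobs in the new zones dead.
\end{enumerate}
Earlier zones are kept intact. Let $o_y$ be the number of batches in phase $y$, and put $P=\sum_yyo_y$. The phases add $8P$ levels, and the zones have total credit at least $10P$. Thus
\begin{equation}\label{eq:2P}
\text{saving}\ge2P+(\text{total credit of the regions}).
\end{equation}

We claim that after step 2 of phase $y$, any $y$ consecutive levels contain at most $10Dmy$ live jobs. The batches span disjoint intervals, so the phase reduces the distance between two labels by at most $8y$. The jobs in question therefore come from $9y$ consecutive old levels. Old regions are separated by zones of at least $14y$ levels, so these levels meet only one region, and at most ten cells. Only cells that were not heavy contribute live jobs, which proves the claim.

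It follows that at the start of phase $y$, each cell has at most $20Dmy$ live jobs. For $y=Y$, this was shown in the preprocessing. At that point there are $g_y\le1+2\sum_{y'>y}o_{y'}$ regions, and at most $11(2K+3)(o_y+g_y)$ heavy cells. Step 3 kills at most $140Dmy$ jobs per batch. Since $\sum_yyg_y\le2Y+2P$, the number of dead jobs at the end is
\begin{equation}\label{eq:dead}
O\bigl(K^2m(P+Y)\bigr).
\end{equation}

\paragraph{The Saving.}
After phase $1$, every live job lies in a region, and each level has at most $10Dm$ live jobs. One of three cases holds.

If at least $N/3$ jobs are dead, then \eqref{eq:dead} and $mY\le2\sqrt N$ give $P=\Omega(N/(mK^2))$. We are done by \eqref{eq:2P}.

If at least $N/3$ live jobs lie in small levels, the regions have credit at least $N/(3m)$, and we are again done by \eqref{eq:2P}.

Otherwise, the regions contain at least $N/(30Dm)$ big levels. In each region, group them consecutively into sets of $2K+3$, and apply Lemma~\ref{lem:big} to each group. There are at most $1+2P$ regions, so the resulting saving is at least
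\[
2P+\frac16\left(\frac{N}{30Dm(2K+3)}-1-2P\right)=\Omega\left(\frac{N}{mK^2}\right),
\]
where we used $N/m\ge n$. Since $K=O(\log n)$, this proves the first statement.

\paragraph{Preemption.}
Let $T$ be the preemptive optimum of an instance with lengths $p_j$, and put $\theta=\max_jp_j/n^3$. Replace job $j$ by a chain of $\lceil p_j/\theta\rceil$ unit-length jobs. There are at most $n^4$ of these, and any schedule for them gives, after scaling by $\theta$, a preemptive schedule for the original jobs.

Cut an optimal preemptive schedule at its completion times. The jobs processed in one piece are pairwise incomparable. Round the amount of each up to a multiple of $\theta$. By the wrap-around rule of McNaughton~\cite{McN59}, a piece of length $\ell$ now fits in $\ell/\theta+n+1$ steps. So the unit-length instance has optimum at most $T/\theta+n(n+1)\le(1+2/n)T/\theta$. For large $n$, the extra factor is absorbed by decreasing $c$; for bounded $n$, we use Graham's bound. \qed

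\section{A Reduction from Small-Set Hitting to Pipelining}\label{sec:red}

\begin{theorem}\label{thm:layers}
For all $\eps,\eta>0$, there is a bounded-error randomized reduction from SAT instances of size $n$ to $L$-Layer Pipelining. It runs in time $2^{O(n^\eta)}$, and has $L\to\infty$ as $n\to\infty$ and $\log_2M\le L^{4+\eps}$.
\end{theorem}

The reduction starts from the following gap, whose proof is deferred to Section~\ref{sec:amp}.

\begin{theorem}[Small-Set Amplification]\label{thm:amp}
Fix $\eps>0$ and a sufficiently small $\eta>0$. There is a bounded-error randomized reduction which, given a SAT instance of size $n$ and a sufficiently large integer $t$, puts $p=2^{-t}$ and outputs a system $(U,\G)$ in time $2^{O(p^{-\eps}n^\eta)}$, such that:
\begin{itemize}
\item (Yes) Some $F\subseteq U$ has $\mu(F)=p$ and $\hit(F)\le p^{1-\eps}$.
\item (No) Every $S\subseteq U$ with $\mu(S)\ge p^3$ has $\hit(S)\ge1-p^3$.
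\end{itemize}
\end{theorem}

\subsection{Construction}

Apply Theorem~\ref{thm:amp} with a small $\eps$, and with the least $t$ such that $p^{-\eps}\ge n^\eta$. Put
\[
h=p^{-2},\qquad k=t/p,\qquad L=\lfloor p^{-1/2+3\eps}\rfloor.
\]

\paragraph{Histories.}
A \emph{block} is an element of $\G^k$. Let $\mathcal H_\ell=(\G^k)^\ell$ be the set of \emph{histories} of $\ell$ blocks. On each $\mathcal H_\ell$, fix an explicit regular multigraph of degree $\Delta=L^{O(1)}$ whose nontrivial normalized eigenvalues have absolute value at most $1/(5L)$. A power of a constant-degree expander will do~\cite{HLW06}. We write $\sigma'\sim\sigma$ for adjacency. By the expander mixing lemma, for any set of density at least $1/(2L)$, all but a $1/(8L)$ fraction of the histories have a neighbor in it.

\paragraph{Layers and Arcs.}
Let $V_\ell=U^h\times\mathcal H_\ell$. For $\ell\ge2$, write a vertex of $V_\ell$ as $(x,\sigma,b)$, where $\sigma\in\mathcal H_{\ell-1}$ and $b=(\Gamma_1,\dots,\Gamma_k)$ is the last block. It receives an arc from $(x',\sigma')\in V_{\ell-1}$ if
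\begin{itemize}
\item $\sigma'\sim\sigma$, and
\item $x'$ is obtained from $x$ by overwriting at most $k$ coordinates, the $i$-th of them with an element of $\Gamma_i$.
\end{itemize}
Finally, duplicate the vertices of each layer equally often, along with their arcs, to reach the common size $M=L|U|^h|\G|^{kL}$. This does not affect the arguments below, which concern only densities.

We have $\log|U|,\log|\G|=O(p^{-2\eps})$ and $kL\le h$. Therefore
\[
\log M=O(p^{-2-2\eps})=L^{4+O(\eps)},
\]
and the running time is $2^{O(p^{-3})}=2^{O(n^{3\eta/\eps})}$. We may choose $\eps$ first and then $\eta$, both arbitrarily small. So Theorem~\ref{thm:layers} follows from the next two lemmas.

\subsection{Completeness}

\begin{lemma}[Completeness]
In the Yes case of Theorem~\ref{thm:amp}, the layered graph is a Yes instance.
\end{lemma}
\begin{proof}
Let $f(x)$ count the coordinates of $x$ in $F$, and let $z(b)$ count the members of the block $b$ that meet $F$. Put $\tau=p^{-2\eps}$. Define functions on histories by $Z_1=0$ and
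\[
Z_\ell(\sigma,b)=\max\Bigl\{0,\ z(b)-\tau+\max_{\sigma'\sim\sigma}Z_{\ell-1}(\sigma')\Bigr\}.
\]
On $V_\ell$, put $g=f+Z_\ell$. Every arc has $f(x')\le f(x)+z(b)$, so
\begin{equation}\label{eq:g}
g(u)\le g(v)+\tau\qquad\text{for every arc }(u,v).
\end{equation}

We show by induction that $\E e^{Z_\ell}\le2$ and $\Pr[Z_\ell>0]\le1/(2L)$. We have $\E e^{z(b)}\le\exp(2kp^{1-\eps})=\exp(2tp^{-\eps})$. Let $Z'$ be the second term in the definition of $Z_\ell$. As $b$ is independent of $\sigma$ and the expander is regular,
\[
\E e^{Z'}\le\exp(2tp^{-\eps}-\tau)\cdot\Delta\cdot2\le\frac1{2L}
\]
for large $t$. Both claims follow.

Sort each layer by increasing $g$, and let $\rho(v)$ be the position of $v$ divided by $M$. For an arc $(u,v)$, the inequality $g\ge f$ and \eqref{eq:g} give $\rho(u)\le\Pr[f\le g(v)+\tau]$. The bound on $\Pr[Z_\ell>0]$ gives $\rho(v)\ge\Pr[f<g(v)]-1/(2L)$. Now $f$ is binomial with variance at least $1/(2p)$, so it takes each value with probability $O(\sqrt p)$. Hence
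\[
\rho(u)-\rho(v)\le O(\tau\sqrt p)+\frac1{2L}\le\frac1L,
\]
and the coloring $\chi=\lceil L\rho\rceil$ is as required.
\end{proof}

\subsection{Soundness}

\begin{lemma}[Soundness]
In the No case of Theorem~\ref{thm:amp}, the layered graph is a No instance.
\end{lemma}
\begin{proof}
Let $S\subseteq V_{\ell-1}$ have density at least $1/L$. We show that a random vertex $(x,\sigma,b)$ of $V_\ell$ has no arc from $S$ with probability at most $3/(4L)$. Put
\[
S_\sigma=\{x':(x',\sigma')\in S\text{ for some }\sigma'\sim\sigma\}.
\]
At least a $1/(2L)$ fraction of the tuples $x'$ appear in $S$ with at least a $1/(2L)$ fraction of the histories. Each such tuple is missing from $S_\sigma$ with probability at most $1/(8L)$. By Markov's inequality, $\mu(S_\sigma)\ge1/(4L)$ except with probability $1/(4L)$. Fix such a $\sigma$.

A \emph{line} in $U^h$ is obtained by fixing all coordinates but one. As long as some line meets $S_\sigma$ in a nonempty set of relative density less than $p^3$, delete that set. Each line is treated at most once, so we lose density at most $hp^3=p\le1/(8L)$. Call the remainder $S'$.

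By McDiarmid's inequality, two subsets of $U^h$ at Hamming distance at least $k$ have densities whose product is at most $e^{-k^2/h}=e^{-t^2}$. So, except with probability $1/(4L)$, the tuple $x$ differs from some $y\in S'$ in at most $k$ coordinates.

Go through these coordinates in order, and replace the $i$-th of them in $y$ by an element of $\Gamma_i$ that keeps $y$ in $S'$. The admissible elements have density at least $p^3$ and do not depend on $\Gamma_i$. Hence each replacement fails with probability at most $p^3$, and $kp^3\le1/(4L)$. If none fails, the final tuple lies in $S_\sigma$ and gives an arc from $S$.
\end{proof}

\subsection{Scheduling Hardness}

The three reductions below follow those of~\cite{Sve11,BN15,DKRSTZ22}. They share one observation.

\begin{lemma}\label{lem:seq}
Suppose each vertex $v$ of a No instance is given a time interval $[b_v,e_v]\subseteq[0,T]$, with $b_v\ge e_u+\theta$ for every arc $(u,v)$. Suppose that the intervals of any $(1-2/L)M$ vertices of one layer span a period of length at least $w$. Then $T\ge Lw+(L-1)\theta$.
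\end{lemma}
\begin{proof}
In layer $\ell$, let $A_\ell$ be the $M/L$ vertices that begin first, and $B_\ell$ the $M/L$ vertices that end last. Put $\alpha_\ell=\max_{v\in A_\ell}b_v$ and $\beta_\ell=\min_{v\in B_\ell}e_v$. The other intervals lie in $[\alpha_\ell,\beta_\ell]$, so $\beta_\ell\ge\alpha_\ell+w$. An arc from $B_{\ell-1}$ to $A_\ell$ gives $\alpha_\ell\ge\beta_{\ell-1}+\theta$.
\end{proof}

Each instance below has size $M\cdot2^{O(L\log L)}$ up to a polynomial, so its logarithm is $O(L^{4+\eps})$. A quasi-polynomial-time algorithm that distinguishes the two cases would solve SAT in randomized time $2^{n^{O(\eta)}}$ for every $\eta>0$, contradicting \eqref{eq:ass}. It thus suffices to exhibit the gaps in terms of $L$.

\begin{proof}[Proof of Theorem~\ref{thm:identical}]
Use $m=(L+2)M$ machines. Replace each vertex by a \emph{bundle} of $L^2$ independent jobs followed by a chain of $L$ jobs. For each arc $(u,v)$, the chain of $u$ precedes the bundle of $v$.

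In the Yes case, run the bundles of color $c$ in layer $\ell$ in step $(\ell-1)(L+2)+c$, on $LM$ machines. Run their chains in the next $L$ steps. The chains of at most two layers are active at once, so the other $2M$ machines suffice for them. The condition $\chi(u)\le\chi(v)+1$ ensures that the precedence constraints hold. The makespan is less than $L^2+3L$.

In the No case, apply Lemma~\ref{lem:seq} to the periods spanned by the bundles, with $\theta=L$ and $w=L(L-2)/(L+2)\ge L-4$. Even with preemption, the makespan is at least $2L^2-5L$. The gap is at least $2-11/L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:related}]
For UMPS, make each vertex a job and each arc a constraint, and assign layer $\ell$ to machine $\ell$. In the Yes case, cut time into periods of $M/L$ steps, and run color $c$ of layer $\ell$ in period $c+2\ell$. The makespan is at most $3M$. In the No case, Lemma~\ref{lem:seq} gives makespan at least $(L-2)M$. The gap is $(L-2)/3$, with $L$ machines.

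For related machines, put $r=2L^2$. Class $\ell\in[L]$ has $(M/L)r^{2\ell}$ machines of speed $r^{L-\ell}$. Replace each vertex of layer $\ell$ by $r^{2\ell}$ chains of $r^{L-\ell}$ unit-length jobs. For each arc $(u,v)$, all jobs of $u$ precede all jobs of $v$. In the Yes case, one color of layer $\ell$ takes one time unit on class $\ell$, so the same pipeline has makespan at most $3L$.

In the No case, consider a schedule of makespan at most $L^2$. A chain runs on one machine at a time, so the classes slower than $\ell$ process at most half of each chain of layer $\ell$. The other classes have total speed at most $2(M/L)r^{L+\ell}$, and each vertex of layer $\ell$ has $r^{L+\ell}$ jobs. Lemma~\ref{lem:seq} therefore applies with $\theta=0$ and $w=(L-2)/4$. So every schedule has makespan at least $L(L-2)/4$, and the gap is $(L-2)/12$.
\end{proof}

\section{Small-Set Amplification}\label{sec:amp}

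In this section, we prove Theorem~\ref{thm:amp}. We pass from Khot's constant gap to a gap that is polynomial in the density, then to an almost perfect gap at density $1/2$, and finally back to small densities. Taking products of hyperedges to obtain a polynomial gap goes back to~\cite{FK04,Kho06}. The idea of combining many rare events into one balanced event was suggested by the scores in~\cite{OAI26b}.

\subsection{Trees in Dense Sets}

Fix $0<\beta<1$. For $S'\subseteq U^t$ and $x\in S'$, consider the $i$-th coordinates of the elements of $S'$ that agree with $x$ before position $i$. Call $i$ \emph{thin} for $x$ if these form a set of density at most $\beta$, and \emph{thick} otherwise. The next lemma is a counting argument in the style of Sauer and Shelah.

\begin{lemma}\label{lem:tree}
If $S\subseteq U^t$ has $\mu(S)>\binom tj\beta^j$, then $S$ has a nonempty subset in which every element has fewer than $j$ thin positions.
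\end{lemma}
\begin{proof}
We use induction on $t$. The claim is vacuous for $j=0$ and trivial for $t=0$. Let $S_u$ be the section of $S$ with first coordinate $u$. If some section has density more than $\binom{t-1}{j-1}\beta^{j-1}$, keep only that section and apply induction with $j-1$. If more than a $\beta$ fraction of the sections have density more than $\binom{t-1}j\beta^j$, keep these and apply induction with $j$. Otherwise
\[
\mu(S)\le\beta\binom{t-1}{j-1}\beta^{j-1}+\binom{t-1}j\beta^j=\binom tj\beta^j.\qedhere
\]
\end{proof}

\subsection{A Polynomial Gap}

\begin{lemma}\label{lem:poly}
For every constant $G\ge1$, there are arbitrarily small constants $p>0$ for which the output of Theorem~\ref{thm:khot} can be mapped in polynomial time to a system such that:
\begin{itemize}
\item (Yes) Some $F$ has $\mu(F)=p$ and $\hit(F)\le p^{3/4}$.
\item (No) Every $S$ has $\hit(S)\ge Gp^{1/4}\sqrt{\mu(S)}$.
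\end{itemize}
\end{lemma}
\begin{proof}
We may assume that $\alpha$ is rational and, by duplicating hyperedges, that $\alpha|\Q|$ is an integer. Choose $\gamma>0$ with $\beta_1:=\beta+d_0\gamma<\alpha$. In the No case, uniformity of the entries shows that a subset of $X$ of density at most $1/2+\gamma$ contains at most a $\beta_1$ fraction of $\Q$. So any set of hyperedges of density more than $\beta_1$ covers more than a $1/2+\gamma$ fraction of $X$.

Put $g=3G$. Let $t$ be a multiple of $4$, and let $p=\alpha^t$ and $r=\lceil\rho t\rceil$. For a small enough constant $\rho>0$ and all large $t$,
\begin{equation}\label{eq:params}
2^rp^{3/4}\le1,\qquad(1+2\gamma)^r\ge g^3,\qquad\binom t{r-1}\beta_1^{t-r+1}\le p/g^2.
\end{equation}
Let $U=\Q^t$. To sample a member, choose one of three rules uniformly.
\begin{enumerate}
\item Divide the positions into four equal groups. Pick a random group and a random tuple, and output all tuples that agree with it outside this group.
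\item With probability $2^rp^{3/4}$, pick independent uniform $v_1,\dots,v_r\in X$, and output all tuples whose hyperedges together cover these points. Otherwise output $\emptyset$.
\item With probability $p^{3/4}$, output $U$. Otherwise output $\emptyset$.
\end{enumerate}

In the Yes case, let $F_0$ be a set of hyperedges of density $\alpha$ inside one half of $X$, and let $F=F_0^t$. Each rule hits $F$ with probability at most $p^{3/4}$.

In the No case, let $q=\mu(S)>0$. It suffices to find one rule that hits $S$ with probability at least $gp^{1/4}\sqrt q$.

If $q\ge g^4p$, use rule 1. By the Loomis--Whitney inequality~\cite{LW49}, the densities of the four projections of $S$ have product at least $q^3$. Their average is thus at least $q^{3/4}\ge gp^{1/4}\sqrt q$.

If $q\le p/g^2$, use rule 3.

In the remaining case, use rule 2. By \eqref{eq:params} and Lemma~\ref{lem:tree} with $\beta_1$ and $j=t-r+1$, the set $S$ has a nonempty subset in which each element has at least $r$ thick positions. Build an element of this subset from left to right. At the $i$-th thick position, for $i\le r$, try to choose a hyperedge containing $v_i$. Given the past, each attempt succeeds with probability more than $1/2+\gamma$. So rule 2 hits $S$ with probability at least $p^{3/4}(1+2\gamma)^r\ge g^3p^{3/4}\ge gp^{1/4}\sqrt q$.
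\end{proof}

\subsection{An Almost Perfect Gap}

\begin{lemma}\label{lem:half}
For every constant $\delta>0$, the output of Theorem~\ref{thm:khot} can be mapped in polynomial time to a system such that:
\begin{itemize}
\item (Yes) Some $F$ has $\mu(F)=1/2$ and $\hit(F)\le1/2+\delta$.
\item (No) Every $S$ with $\mu(S)\ge\delta$ has $\hit(S)\ge1-\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
Take $(U,\G)$ from Lemma~\ref{lem:poly}, with $G$ large and $p$ small, and put $a=Gp^{1/4}$. Let $h\le1/p$ be the least integer with $(1-p)^h\le1/2$, and let $k=\lceil\sqrt h/(a\delta^{3/2})\rceil$. The new universe is $U^h$. To sample a member, pick independent uniform $x\in U^h$ and $\Gamma_1,\dots,\Gamma_k\in\G$, and output
\[
\{y:\ y_i\in\{x_i\}\cup\Gamma_1\cup\dots\cup\Gamma_k\text{ for all }i\}.
\]

In the Yes case, the tuples with a coordinate in $F$ have density between $1/2$ and $1/2+p$. They are hit with probability at most
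\[
\frac12+p+kp^{3/4}\le\frac12+p+\frac1{G\delta^{3/2}}+p^{3/4}\le\frac12+\delta.
\]
After duplicating every element of the universe, we can pass to a subset of density exactly $1/2$.

For the No case, let $e\ge0$ be a nonzero function on $U$, with norms taken under the uniform measure. Give each $u\in U$ the demand $\nu(u)=a\,e(u)/(\|e\|_2|U|)$. By Cauchy--Schwarz, every $S\subseteq U$ has $\nu(S)\le a\sqrt{\mu(S)}\le\hit(S)$. By the max-flow min-cut theorem, there is a randomized rule that picks an element of a random member, or nothing, and picks each $u$ with probability exactly $\nu(u)$. Repeating the rule with fresh members, we can sample from the distribution proportional to $e$. This uses $\|e\|_2/(a\|e\|_1)$ members in expectation.

Now let $S\subseteq U^h$ have density at least $\delta$. We turn $x$ into a uniform element $y$ of $S$ by the coordinatewise coupling of Marton~\cite{Mar86}. Let $\varphi_i(y_1,\dots,y_i)$ be the probability that a uniform completion of this prefix lies in $S$. Given $y_1,\dots,y_{i-1}$, the desired density of $y_i$ is $\psi=\varphi_i/\varphi_{i-1}$. Put $y_i=x_i$ with probability $\min\{1,\psi(x_i)\}$. Otherwise sample $y_i$ proportionally to $e=\max\{0,\psi-1\}$, using the rule above.

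The second option occurs with probability $\|e\|_1$, so this coordinate uses $\|e\|_2/a\le\|\psi-1\|_2/a$ members in expectation. The prefix has density $\varphi_{i-1}/\mu(S)$. Averaging over it, the expected total number of members used is at most
\[
\frac1{a\mu(S)}\sum_{i=1}^h\|\varphi_i-\varphi_{i-1}\|_2\le\frac{\sqrt{h\mu(S)}}{a\mu(S)}\le\delta k.
\]
Here the norms are under the uniform measure on $U^h$, and we used that martingale differences are orthogonal. By Markov's inequality, $k$ members suffice with probability at least $1-\delta$. In that event, $y$ lies in both $S$ and the sampled set.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:amp}}

Choose a constant $\rho>0$ such that $r=\lceil\rho t\rceil$ satisfies $\binom tr2^r\le2^{\eps t/4}$ for all large $t$. Then choose $\delta>0$ with
\[
\delta^\rho<1/16\qquad\text{and}\qquad\frac{1+2\delta}{1-\delta}\le2^{\eps/4}.
\]
Let $(U_0,\G_0)$ be the system of Lemma~\ref{lem:half}, and put $U=U_0^t$. To sample a \emph{box}, pick independent $\Gamma_1,\dots,\Gamma_t\in\G_0$, and take all tuples $u$ with $u_i\in\Gamma_i$ for all but at most $r$ positions. A member of $\G$ is the union of $w=\lceil3t(1-\delta)^{-t}\rceil$ independent boxes. Since $tw\le p^{-\eps}$ for large $t$, the system can be constructed in time $2^{O(p^{-\eps}n^\eta)}$.

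In the Yes case, let $F_0$ be the set given by Lemma~\ref{lem:half}, and let $F=F_0^t$, of density $p$. A box meets $F$ only if at least $t-r$ of the $\Gamma_i$ meet $F_0$. Hence
\[
\hit(F)\le w\binom tr\Bigl(\frac12+\delta\Bigr)^{t-r}\le4t\cdot2^{\eps t/2}p\le p^{1-\eps}.
\]

In the No case, let $\mu(S)\ge p^3$. Then $\mu(S)>2^t\delta^{\rho t}\ge\binom tr\delta^r$. By Lemma~\ref{lem:tree}, $S$ has a nonempty subset in which each element has fewer than $r$ thin positions. Build an element of this subset from left to right, trying to choose $u_i\in\Gamma_i$ at each thick position. Given the past, each attempt succeeds with probability at least $1-\delta$. So a box meets $S$ with probability at least $(1-\delta)^t$, and $\hit(S)\ge1-e^{-3t}\ge1-p^3$. \qed

\end{document}
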